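\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathsf c}
\newcommand{\hh}{\mathsf h}
\newcommand{\te}{\mathsf t}
\newcommand{\tr}{\operatorname{tr}}

\title{Convexity, sumsets, and six-cycles in incidence graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be strictly convex or concave and let $A,C$ be sets of $n$ reals.
We prove that $|f(A)+C|^4|A-A|^3\ge n^{9-o(1)}$, that
$|A-A||f(A)-f(A)|\ge n^{8/3-o(1)}$, and that $|A+f(A)|\ge n^{47/36-o(1)}$.
These improve theorems of Li and Roche-Newton and their later refinements.
We also raise the sumset exponent for convex sets from $8/5$ to $29/18$,
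and the real sum-product exponent from $135/101$ to $218/163$.
The main tool is a bound for the sixth Schatten norm of an incidence matrix.
\end{abstract}

\maketitle

\section{Introduction}

All sets called $A,B,C,X,Y$ are finite nonempty sets of reals. We write
$F\lesssim G$ if for every $\varepsilon>0$ we have
$F\ll_\varepsilon n^\varepsilon G$, with a constant depending only on
$\varepsilon$. In this section $|A|=n$, and each of $f,g$ is strictly convex
or strictly concave on an interval containing the set to which it is applied.

\subsection*{Previous results}
Improving on Elekes, Nathanson and Ruzsa \cite{ENR}, Li and Roche-Newton
\cite{LR} proved that for $|C|\asymp n$,
\begin{equation}\label{eq:LR}
|f(A)+C|^6|A-A|^5\gtrsim n^{14},\qquad
|f(A)+C|^{10}|A+A|^9\gtrsim n^{24},
\end{equation}
and that $|A+f(A)|\gtrsim n^{24/19}$. Stevens and Warren \cite{SW} proved
$|A+B||f(A)+g(B)|\gtrsim n^{49/19}$ for $|B|=n$, and hence
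$|A+f(A)|\gtrsim n^{49/38}$. Bloom \cite{Bl} proved
$|A-A||f(A)-f(A)|\gtrsim n^{13/5+1/4175}$.

For convex sets, Cushman \cite{Cu} obtained the exponents $46/29$ for sums
and $8/5+1/3440$ for differences. His arguments use third-moment bounds, so
they can be combined with the decomposition in \cite[\S3.1]{Bl} to treat
general pairs $A,f(A)$; see also \cite[Lemma 5.1]{ZWZ}. Cushman, Demeter and
Wu \cite{CDW} then proved $|A+A|\gtrsim n^{8/5}$ and $|A-A|\gtrsim n^{5/3}$
for convex sets. The best real sum-product exponent known to us is $135/101$,
due to Zhang, Wang and Zeng \cite{ZWZ}.

\subsection*{New results}

\begin{theorem}\label{thm:C}
For every $C$,
\[
|f(A)+C|^4|A-A|^3\gtrsim n^7|C|^2,\qquad
|f(A)+C|^{22}|A+A|^{18}\gtrsim n^{40}|C|^{11}.
\]
\end{theorem}

If $|C|=n$ and $|f(A)+C|=Ln$, this says that
\[
|A-A|\gtrsim n\,(n/L^2)^{2/3},\qquad |A+A|\gtrsim n\,(n/L^2)^{11/18}.
\]
In this form \eqref{eq:LR} has the exponents $3/5$ and $5/9$, and Cushman's
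arguments give $3/5+1/3440$ and $17/29$. So Theorem~\ref{thm:C} is stronger
throughout the nontrivial range of $L$.

\begin{theorem}\label{thm:sym}
Let $|A|=|B|=n$. Then
\begin{align}
|A-A|\,|f(A)-f(A)|&\gtrsim n^{8/3},\label{eq:dd}\\
|A-A|^{33}\,|f(A)+f(A)|^{36}&\gtrsim n^{91},\label{eq:ds}\\
|A+B|\,|f(A)+g(B)|&\gtrsim n^{47/18},\label{eq:ss}\\
|A+f(A)|&\gtrsim n^{47/36}.\label{eq:af}
\end{align}
\end{theorem}

\begin{corollary}\label{cor}
\textup{(a)} If $A$ is convex, meaning that its consecutive gaps strictly
increase, then $|A+A|\gtrsim n^{29/18}$.

\textup{(b)} For every $A$ we have $|A+A|^{97}|AA|^{66}\gtrsim n^{218}$.
\end{corollary}

The table compares exponents of $n$. The starred entries are what one gets
by combining \cite{Bl} and \cite{Cu} as described above.

\begin{center}\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|l|l}
Quantity & \cite{LR} & Best previous & This paper\\ \hline
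$\max\{|A-A|,|f(A)+f(A)|\}$ & $14/11$ & $\approx1.2966^*$
 & $91/69\approx1.3188$\\
$\max\{|A-A|,|f(A)-f(A)|\}$ & $14/11$ & $\approx1.3001^*$
 & $4/3\approx1.3333$\\
$\max\{|A+A|,|f(A)+f(A)|\}$ & $24/19$ & $75/58\approx1.2931^*$
 & $47/36\approx1.3056$\\
$|A+f(A)|$ & $24/19$ & $49/38\approx1.2895$ & $47/36\approx1.3056$\\
$|A+A|$, $A$ convex & & $8/5=1.6$ & $29/18\approx1.6111$\\
$\max\{|A+A|,|AA|\}$ & & $135/101\approx1.3366$ & $218/163\approx1.3374$
\end{tabular}
\end{center}

Taking $f=\log$ in \eqref{eq:ds} also gives
$\max\{|A-A|,|AA|\}\gtrsim n^{91/69}$.

\subsection*{Method and external inputs}
The Szemer\'edi--Trotter theorem counts the edges of an incidence graph. We
count its closed walks of length six instead (Theorem~\ref{thm:hex}).
Six-cycles were proposed as a route to incidence bounds by de Caen and
Sz\'ekely \cite{dCS}. Our proof is inspired by \cite{CDW}, where $L^2$
orthogonality is interpolated with the boundedness of the Hilbert transform
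inside an induction on scales. We work with matrices, and use triangular
truncation in place of the Hilbert transform. This removes the need for
translation invariance. The second new ingredient is a triangle count
(Proposition~\ref{prop:sum}) that exploits this extra freedom.

For a matrix $M$ with singular values $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$,
let $\|M\|_p=(\sum_\nu\sigma_\nu(M)^p)^{1/p}$. Thus $\|M\|_\infty$ is the
operator norm. For real $M$ we have $\|M\|_6^6=\tr\big((MM^T)^3\big)$, which
is monotone in the entries when these are nonnegative. For a $0/1$ matrix,
$e(M)=\|M\|_2^2$ is the number of ones. We use Weyl's inequalities, such as
$\sigma_\nu(M'+M'')\le\|M'\|_\infty+\sigma_\nu(M'')$, the Riesz--Thorin
theorem for the norms $\|\cdot\|_p$ (see \cite{GK,Si}), and the following
three results.

\begin{itemize}
\item[(E1)] (Macaev; see \cite[Chapter III]{GK}.) For $1<p<\infty$, the map
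sending a square matrix to its strictly upper triangular part is bounded in
$\|\cdot\|_p$ by a constant depending only on $p$.

\item[(E2)] (\cite[Theorem 1.1]{CDW}.) If $S$ is a finite subset of the graph
of a strictly convex or concave function on $\R$, then
$s_1+s_2+s_3=s_4+s_5+s_6$ has $O_\varepsilon(|S|^{3+\varepsilon})$ solutions
in $S$, uniformly in the function.

\item[(E3)] (\cite[Lemma 4.1]{ZWZ}, deduced there from
\cite[Proposition 1]{RS}.) If $A\subset(0,\infty)$ and $|A|=n$, then
$d^\times(A)|AA|^{12}|A+A|^{16}\gtrsim n^{38}$, where
\[
d^\times(A)=\sup_{Y\subset\R\setminus\{0\}}
\frac{\sum_x r_{A/Y}(x)^3}{|A||Y|^2}.
\]
\end{itemize}
Here $r_{A/Y}$, $r_{A-Y}$ and so on count representations. The input (E2) is
needed only for Theorem~\ref{thm:sym}, and (E3) only for
Corollary~\ref{cor}(b).

\section{A sixth-moment incidence theorem}

\begin{theorem}\label{thm:hex}
Let $\gamma$ be the graph of a strictly convex or concave $f:\R\to\R$. Let
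$U,V\subset\R^2$ be finite sets, each with at most $N$ distinct first
coordinates. Let $M$ be a $0/1$ matrix on $U\times V$ such that $M(u,v)=1$
only if $u+v\in\gamma$. Suppose that its row sums are at most $d_1$ and its
column sums are at most $d_2$. Then for every $\varepsilon>0$ we can write
$M=M'+M''$ with
\[
\|M'\|_\infty^2\ll_\varepsilon\max(d_1,d_2),\qquad
\|M''\|_6^6\ll_\varepsilon N^\varepsilon d_1d_2\,e(M).
\]
\end{theorem}

It will matter that the loss depends on $N$ and not on $|U|$ or $|V|$.

For $u\in U$ put $\ell_u(z)=f(z+u_1)-u_2$, so that $u+v\in\gamma$ if and only
if $v_2=\ell_u(v_1)$. If $u\ne u'$, then $\ell_u-\ell_{u'}$ is either a
nonzero constant or a continuous strictly monotone function. So it has at most
one zero, and it changes sign there. In particular, two distinct rows of $M$
have a common one in at most one column.

\begin{lemma}\label{lem:slab}
Let $z_0<\dots<z_D$ be such that $u\mapsto\ell_u(z_i)$ is injective on $U$
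for each $i$. Let $\chi_i(u,u')=1$ if $u\neq u'$ and $\ell_u-\ell_{u'}$ has a
zero in $(z_{i-1},z_i)$, and let $\chi_i(u,u')=0$ otherwise. Let
$U_1,\dots,U_D\subset U$ cover each element at most $r$ times. If $G_i$ is a
matrix on $U\times U$ supported on $\{(u,u')\in U_i^2:\chi_i(u,u')=1\}$, then
for every $\eta>0$,
\[
\Big\|\sum_iG_i\Big\|_3^3\ll_\eta r^{1+\eta}\sum_i\|G_i\|_3^3 .
\]
\end{lemma}

\begin{proof}
Let $P_i$ be the coordinate projection onto $U_i$, and let $\circ$ denote the
entrywise product. For a $D\times D$ block matrix $H$ with diagonal blocks
$H_1,\dots,H_D$, each indexed by $U\times U$, put
\[
\mathcal T H=\sum_iP_i(\chi_i\circ H_i)P_i .
\]
The $\chi_i$ have disjoint supports, so $\|\mathcal TH\|_2\le\|H\|_2$.

Let $3<p<\infty$ and
$s_i(u,u')=\operatorname{sgn}(\ell_u(z_i)-\ell_{u'}(z_i))$. If $U$ is ordered
by the values $\ell_u(z_i)$, entrywise multiplication by $s_i$ is the
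difference of two triangular truncations. Entrywise,
$\chi_i=\frac14(s_i-s_{i-1})^2$. So (E1) gives
$\|\chi_i\circ H_i\|_p\ll_p\|H_i\|_p$.

Now $\mathcal TH=J\operatorname{diag}(\chi_i\circ H_i)J^T$, where
$J=(P_1\ \cdots\ P_D)$ satisfies
$\|J\|_\infty^2=\|\sum_iP_i\|_\infty\le r$. Passing to the block diagonal is
a contraction in $\|\cdot\|_p$, so $\|\mathcal TH\|_p\ll_p r\|H\|_p$.
Interpolation between $2$ and $p$ gives
\[
\|\mathcal TH\|_3^3\ll_p r^{p/(p-2)}\|H\|_3^3 .
\]
Take $p$ large and $H=\operatorname{diag}(G_1,\dots,G_D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hex}]
Put $\eta=\varepsilon/4$ and let $D=2^m$ be sufficiently large in terms of
$\eta$. We prove by induction on $k+l$ that if $U$ and $V$ have at most $D^k$
and $D^l$ first coordinates respectively, then $M=M'+M''$ with
\begin{equation}\label{eq:ind}
\|M'\|_\infty^2\le(m+1)^2\max(d_1,d_2),\qquad
\|M''\|_6^6\le\Lambda_{k+l}\,d_1d_2\,e(M),
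\end{equation}
where $\Lambda_q=D^{1+2\eta q}$. The theorem follows on taking
$k=l=\lceil\log_DN\rceil$.

If $l=0$, every row has at most one nonzero entry. If $k=0$, the same holds
for every column. In both cases $\|M\|_\infty^2\le\max(d_1,d_2)$, and we take
$M''=0$.

Let $k,l\ge1$. The statement is invariant under transposition, so assume
$d_1\ge d_2$. Choose $z_0<\dots<z_D$ as in Lemma~\ref{lem:slab} so that the
slabs $(z_{i-1},z_i)\times\R$ partition $V$ into sets $V_i$, each with at most
$D^{l-1}$ first coordinates. Let $d(u,i)$ be the number of ones in row $u$
within the columns $V_i$. Split $M=M_0+\dots+M_m$ by assigning these ones to
$M_j$, where $j\le m$ is the largest integer with $d(u,i)\le2^{-j}d_1$.

Fix $j$ and let $M_{ji}$ be the restriction of $M_j$ to the columns $V_i$.
Each row is nonzero in at most $r=2^{j+1}\le2D$ of the matrices $M_{ji}$.
Indeed, for $j<m$ each such occurrence uses more than $2^{-j-1}d_1$ ones, and
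for $j=m$ there are only $D$ slabs.

Put $s=(m+1)^2d_1$. By induction, $M_{ji}=M_{ji}'+M_{ji}''$ with
\[
\|M_{ji}'\|_\infty^2\le s,\qquad
\|M_{ji}''\|_6^6\le\Lambda_{k+l-1}2^{-j}d_1d_2\,e(M_{ji}).
\]
Let $G_i$ be $M_{ji}M_{ji}^T$ with its diagonal replaced by zeros. It is a
$0/1$ matrix, so $\|G_i\|_2^2$ is the sum of its entries, which is at most
$d_2e(M_{ji})$. By Weyl's inequalities, its eigenvalues
$\mu_1\ge\mu_2\ge\cdots$ satisfy
\[
-d_1\le\mu_\nu\le\sigma_\nu(M_{ji})^2\le2s+2\sigma_\nu(M_{ji}'')^2 .
\]
Hence either $|\mu_\nu|\le4s$ or $0<\mu_\nu\le4\sigma_\nu(M_{ji}'')^2$. It
follows that
\[
\|G_i\|_3^3\le4s\|G_i\|_2^2+64\|M_{ji}''\|_6^6
\ll\big((m+1)^2+2^{-j}\Lambda_{k+l-1}\big)d_1d_2\,e(M_{ji}).
\]
Apply Lemma~\ref{lem:slab}, with $U_i$ the set of nonzero rows of $M_{ji}$.
Since $r=2^{j+1}\le 2D\le2\Lambda_{k+l-1}$, the matrix $G=\sum_iG_i$ satisfies
\[
\|G\|_3^3\ll_\eta D^\eta(m+1)^2\Lambda_{k+l-1}\,d_1d_2\,e(M).
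\]

The matrix $M_jM_j^T-G$ is diagonal, with entries in $[0,d_1]$. So
$\sigma_\nu(M_j)^2-d_1$ is at most the $\nu$th largest eigenvalue of $G$, and
\[
\sum_\nu\big(\sigma_\nu(M_j)-\sqrt{d_1}\big)_+^6
\le\sum_\nu\big(\sigma_\nu(M_j)^2-d_1\big)_+^3\le\|G\|_3^3 .
\]
Truncating the singular values of $M_j$ at $\sqrt{d_1}$ therefore gives
$M_j=M_j'+M_j''$ with $\|M_j'\|_\infty\le\sqrt{d_1}$ and
$\|M_j''\|_6^6\le\|G\|_3^3$.

Put $M'=\sum_jM_j'$ and $M''=\sum_jM_j''$. The first bound in \eqref{eq:ind}
holds by the triangle inequality. The second holds with the constant
$O_\eta\big((m+1)^8D^\eta\big)\Lambda_{k+l-1}$. This is at most
$\Lambda_{k+l}$, because $D$ is large in terms of $\eta$.
\end{proof}

\section{Three measures of additive structure}

\subsection*{A reduction}
Call $f$ \emph{admissible} if it is a strictly monotone bijection $\R\to\R$
that is strictly convex or strictly concave. Then $f^{-1}$ is also admissible.

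For any strictly convex or concave $f$, the slopes of the chords between
consecutive points of $A$ form a strictly monotone sequence. So there is a
block of at least $|A|/2$ consecutive points on which these slopes are all
positive or all negative. On that block $f$ agrees with an admissible
function. To construct one, integrate a strictly monotone function of constant
sign, bounded away from zero, whose mean on each gap is the given slope. Thus,
after discarding at most half of each set, \emph{we may assume from now on
that $f$ and $g$ are admissible}. The letter $n$ now denotes an upper bound
for $|A|$ and $|B|$.

\subsection*{The parameters}
Let $M_A[X,Y]$ be the matrix $(1_A(x+y))_{x\in X,y\in Y}$. Define
\begin{gather*}
\cc(A)=\sup_{X,Y}\frac{e(M_A[X,Y])}{(|X||Y|)^{2/3}},\qquad
\hh(A)=\sup_{X,Y}\frac{\|M_A[X,Y]\|_6}{(|X||Y|)^{1/6}},\\
\te(A)^6=\#\{a_1+a_2+a_3=a_4+a_5+a_6: a_i\in A\}
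=\sum_{x,y}r_{A-A}(x)r_{A-A}(y)r_{A-A}(x+y).
\end{gather*}
The first is a form of what Bloom \cite{Bl} calls control. We write
$\widehat w(\xi)=\sum_xw(x)\xi(x)$, where $\xi$ ranges over the characters of
a finitely generated subgroup of $\R$ containing the relevant sets, with Haar
probability measure. Then $\te(A)=\|\widehat{1_A}\|_{L^6}$.

All three parameters are monotone under inclusion and subadditive under
disjoint unions. For $M=M_A[X,Y]$ we have
\begin{equation}\label{eq:triv}
e(M)\le\|M\|_\infty(|X||Y|)^{1/2},\qquad \|M\|_\infty\le|A|.
\end{equation}
It follows that $1\le\cc(A)\le\hh(A)\le|A|$. Also $1\le\te(A)\le|A|$.
Applying the definition of $\cc$ with $X=\{x:r_{A-Y}(x)\ge\lambda\}$, and then
summing over dyadic $\lambda\le n$, gives
\begin{equation}\label{eq:control}
|\{x:r_{A-Y}(x)\ge\lambda\}|\le\frac{\cc(A)^3|Y|^2}{\lambda^3},\qquad
\sum_xr_{A-Y}(x)^3\lesssim\cc(A)^3|Y|^2 .
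\end{equation}

The next proposition applies Theorem~\ref{thm:hex} to the configuration of
points and curves used in \cite{ENR,LR}.

\begin{proposition}\label{prop:proj}
Let $P,Q\subset\R$ satisfy $|P||Q|\le(2n)^6$. Suppose that $r_{P+Q}(a)\ge r$
for all $a\in A$, where $r$ is a positive integer. Put $B=f(A)$ and
$\Theta=(|P||Q|)^2/r^3$. Then
\[
\hh(B)^3\lesssim\Theta,\qquad \te(B)^6\lesssim\Theta|B|^3 .
\]
\end{proposition}

\begin{proof}
We first show that if $M=M_B[X,Y]$ has row sums at most $d_1$ and column sums
at most $d_2$, then
\begin{equation}\label{eq:proj}
\|M\|_6^6\lesssim\Theta\,d_1d_2\,e(M),
\end{equation}
uniformly in $X$ and $Y$. We may assume that $1\le d_2\le d_1\le|A|$ and that
$|P|\ge|Q|$.

Choose exactly $r$ representations $a=p+q$ for each $a\in A$. Define a $0/1$
matrix $\widetilde M$ with rows $P\times X$ and columns $Q\times Y$ as
follows. Its entry at $((p,x),(q,y))$ is one when $(p,q)$ is a chosen
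representation and $x+y=f(p+q)$. Then
\[
\sum_{p,q}\widetilde M((p,x),(q,y))=rM(x,y),\qquad e(\widetilde M)=re(M).
\]
Assign to each row the least number of the form $\delta_1=2^ird_1/|P|$,
$i\ge0$, that is at least its row sum. This partitions the rows into
$O(\log 2n)$ classes. For fixed $x$, the rows $(p,x)$ contain at most $rd_1$
ones in total. So at most $2rd_1/\delta_1$ of them lie in the class
$\delta_1$; for $i=0$ this is trivial. Partition the columns in the same way,
with parameters $\delta_2\ge rd_2/|Q|$.

Thus $M$ is a sum of $O(\log^22n)$ matrices $r^{-1}J_1HJ_2^T$. Here $H$ is the
block of $\widetilde M$ given by a pair of classes, $J_1$ adds together the
rows with the same $x$, and $J_2^T$ adds together the columns with the same
$y$. We have $\|J_i\|_\infty^2\le2rd_i/\delta_i$ for $i=1,2$. Apply
Theorem~\ref{thm:hex} to each $H$, with $N=|P|$. We obtain $M=M'+M''$, where
\begin{align*}
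\|M'\|_\infty^2&\lesssim\max_{\delta_1,\delta_2}
\frac{d_1d_2}{\delta_1\delta_2}(\delta_1+\delta_2)
\le\frac{d_1|Q|+d_2|P|}{r},\\
\|M''\|_6^6&\lesssim\max_{\delta_1,\delta_2}
\Big(\frac{d_1d_2}{\delta_1\delta_2}\Big)^3\delta_1\delta_2\,re(M)
\le\Theta\,d_1d_2\,e(M).
\end{align*}
Since $d_1\le|A|\le|P|^2/r$, we have $(d_1|Q|/r)^2\le\Theta d_1$. Since
$r\le|Q|$, we have $(d_2|P|/r)^2\le\Theta d_2^2$. Therefore
$\|M'\|_\infty^4\lesssim\Theta d_1d_2$. Each $\sigma_\nu(M)$ is at most
$2\|M'\|_\infty$ or at most $2\sigma_\nu(M'')$. Hence
$\|M\|_6^6\ll\|M'\|_\infty^4e(M)+\|M''\|_6^6$, which proves \eqref{eq:proj}.

\emph{The bound for $\te(B)$.} The group generated by $B$ is isomorphic to
some $\mathbb Z^d$. Let $X$ be a box in it, and let $Y=B-X$. Then
$MM^T(x,x')=r_{B-B}(x-x')$, so $\|M\|_6^6/|X|\to\te(B)^6$ as the sides of the
box tend to infinity. Apply \eqref{eq:proj} with $d_1=d_2=|B|$ and
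$e(M)=|B||X|$.

\emph{The bound for $\hh(B)$.} Let $M=M_B[X,Y]\ne0$ be arbitrary. Partition
its nonzero rows into $O(\log2n)$ classes $X'$, on each of which the row sums
of $M$ lie in a range $(d_1/2,d_1]$. Partition the nonzero columns likewise
into classes $Y'$, with ranges $(d_2/2,d_2]$.

Some block $H=M_B[X',Y']$ has $e(H)\gtrsim e(M)$. We have $d_1|X'|\le2e(M)$
and $d_2|Y'|\le2e(M)$. So \eqref{eq:triv} and \eqref{eq:proj} give
\[
\frac{e(M)^6}{(|X'||Y'|)^3}\lesssim\|H\|_6^6
\lesssim\Theta\frac{e(M)^3}{|X'||Y'|}.
\]
Thus $e(M)^3\lesssim\Theta(|X||Y|)^2$, and so $\cc(B)^3\lesssim\Theta$.

Now let $H=M_B[X',Y']$ be any of the blocks. The definition of $\cc(B)$ gives
\[
d_1\le\frac{2\cc(B)|Y|^{2/3}}{|X'|^{1/3}},\qquad
d_2\le\frac{2\cc(B)|X|^{2/3}}{|Y'|^{1/3}},\qquad
e(H)\le\cc(B)(|X'||Y'|)^{2/3}.
\]
Hence $d_1d_2e(H)\lesssim\Theta|X||Y|$, and \eqref{eq:proj} gives
$\|H\|_6^6\lesssim\Theta^2|X||Y|$. Summing over the blocks with the triangle
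inequality yields $\hh(B)^6\lesssim\Theta^2$.
\end{proof}

\begin{lemma}\label{lem:local}
Every $A$ with $|A|\le n$ has nonempty subsets $A'$ and $A''$ such that
\[
\hh(f(A'))\lesssim\frac{|A'|}{\cc(A)},\qquad
\te(f(A'))\lesssim\frac{|A'|}{\cc(A)^{1/2}},\qquad
\te(f(A''))\lesssim\frac{n^{1/2}|A''|}{\te(A)}.
\]
\end{lemma}

\begin{proof}
Choose $P,Q$ with
$\sum_{a\in A}r_{P+Q}(a)\ge\frac12\cc(A)(|P||Q|)^{2/3}$. By \eqref{eq:triv}
and $\cc(A)\ge1$, we have $|P||Q|\le(2n)^6$. Dyadic pigeonholing gives
$A'\subset A$ and an integer $r\geq1$ such that $r_{P+Q}\ge r$ on $A'$ and
$r|A'|\gtrsim\cc(A)(|P||Q|)^{2/3}$. Proposition~\ref{prop:proj} applies to
$A'$ with $\Theta\lesssim|A'|^3/\cc(A)^3$, and gives the first two bounds.

For the third, let $\phi=r_{A+A+A-A-A}$. Then $\sum_{a\in A}\phi(a)=\te(A)^6$
and $\|\widehat\phi\|_{L^{6/5}}=\te(A)^5$. Since $\phi\le n^4$, dyadic
pigeonholing gives $A''\subset A$ and $r$ such that $\phi\ge r$ on $A''$ and
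$r|A''|\gtrsim\te(A)^6$. Put
$F(\xi,\zeta)=\sum_{a\in A''}\xi(a)\zeta(f(a))$. By (E2),
$\|F\|_{L^6}\lesssim n^{1/2}$. Moreover,
\[
\sum_{a\in A''}\phi(a)\zeta(f(a))
=\int F(\xi,\zeta)\overline{\widehat\phi(\xi)}\,d\xi .
\]
Take $L^6$ norms in $\zeta$. Expanding the sixth power shows that the norm of
the left side is at least $r\,\te(f(A''))$. By H\"older's inequality, the norm
of the right side is at most $\|F\|_{L^6}\te(A)^5$. The third bound follows.
\end{proof}

Call a set \emph{large} if its size lies between
$\frac12n(\log_22n)^{-5}$ and $n$. Normalize the parameters by
\[
\kappa(A)=\frac{\cc(A)^3}{n^2},\qquad
\rho(A)=\frac{\hh(A)^3}{n^2},\qquad
\tau(A)=\frac{\te(A)^6}{n^5},
\]
and note that $\kappa\le\rho$. The next proof is a greedy decomposition in the
manner of Shakan \cite{Sha} and Bloom \cite{Bl}.

\begin{proposition}\label{prop:dual}
If $n/2\le|A|\le n$, there is a large set $A_0\subset A$ such that, with
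$A_1=f(A_0)$, each of the products
\[
\kappa(A_0)\rho(A_1),\quad\kappa(A_0)\tau(A_1),\quad\tau(A_0)\tau(A_1),\quad
\rho(A_0)\kappa(A_1),\quad\tau(A_0)\kappa(A_1)
\]
is $\lesssim1/n$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a monotone set function with values in $[1,n]$, and let
$\beta$ be subadditive. Suppose that every nonempty $T\subset A$ has a
nonempty subset $T'$ with $\beta(f(T'))\le\Lambda|T'|/\alpha(T)$. Starting
from any nonempty $T_1\subset A$, put $T_{i+1}=T_i\setminus T_i'$ until
nothing remains.

Group the indices $i$ by the dyadic range $[\alpha_0,2\alpha_0)$ containing
$\alpha(T_i)$. For one group, the union $S$ of the sets $T_i'$ has size at
least $|T_1|/\log_22n$. The set $S$ lies in $T_i$ for the first index $i$ of
the group, so $\alpha(S)\le2\alpha_0$. By subadditivity,
$\beta(f(S))\le\Lambda n/\alpha_0$. Hence $\alpha(S)\beta(f(S))\le2\Lambda n$.

By Lemma~\ref{lem:local}, this applies with $(\alpha,\beta)=(\cc,\hh)$ or
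$(\cc^{1/2},\te)$ and $\Lambda\lesssim1$. It also applies with
$(\alpha,\beta)=(\te,\te)$ and $\Lambda\lesssim n^{1/2}$. These choices bound
the first three products. The first two choices, applied to $f^{-1}$, bound
the last two. Each bound passes to subsets, so we may perform the five
refinements one after another.
\end{proof}

\section{Lower bounds for difference sets and sumsets}

For difference sets we use the argument of \cite{Cu,CDW}.

\begin{lemma}\label{lem:diff}
If $A$ is large and $|A-A|\le Kn$, then $K^3\kappa(A)\tau(A)\gtrsim1$.
\end{lemma}

\begin{proof}
Call $x$ popular if $r_{A-A}(x)\ge|A|^2/(6Kn)$. At most $|A|^2/6$ pairs have
an unpopular difference. So for at least half of the triples
$(a,b,c)\in A^3$, all of $a-b$, $b-c$ and $a-c$ are popular. The sum of the
squares of the fibre sizes of the map $(a,b,c)\mapsto(a-b,b-c)$ is
$\sum_xr_{A-A}(x)^3$, which is $\lesssim\kappa(A)n^4$ by \eqref{eq:control}.
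By Cauchy--Schwarz, there are $\gtrsim n^2/\kappa(A)$ pairs $(x,y)$ with $x$,
$y$ and $x+y$ all popular. Therefore
$\tau(A)n^5=\te(A)^6\gtrsim(n/K)^3n^2/\kappa(A)$.
\end{proof}

For sumsets we also use $\hh$. The use of popular sums and rich elements in
Step 1 below follows \cite{RS,Cu,CDW}. Traces of cubes of matrices such as $W$
appear in Shkredov's eigenvalue method \cite{Shk}. Put
\[
\omega(A)=\kappa(A)^4\rho(A)^2\tau(A)^5 .
\]

\begin{proposition}\label{prop:sum}
If $A$ and $B$ are large and $|A+B|\le Kn$, then
$K^{36}\omega(A)\omega(B)\gtrsim1$.
\end{proposition}

\begin{proof}
Write $\cc_A=\cc(A)$, and similarly for the other parameters. Call $s$ popular
if $r_{A+B}(s)\ge r_0:=|A||B|/(8Kn)$. At most $|A||B|/8$ pairs have an
unpopular sum. So the set
\[
U=\{a\in A: a+b\text{ is popular for at least }3|B|/4\text{ elements }b\in B\}
\]
has size at least $|A|/2$. Define
\[
U_x=\{u\in U:u+x\in U\},\qquad \delta(x)=|U_x|,\qquad
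E=\sum_x\delta(x)^2=\sum_{u,v\in U}\delta(v-u).
\]
Define a symmetric matrix $W$ on $U\times U$ and a threshold $\theta$ by
\[
W(u,v)=\sum_xr_{B-B}(x)1_U(u+x)1_U(v+x),\qquad
\theta=\frac{E\,r_0^2|B|^2}{64\,\te_A^4\te_B^2}.
\]
Let $\Gamma=\{(u,v)\in U^2:W(u,v)>\theta\}$. A \emph{triangle} is an ordered
triple $(u,v,w)$, with repetitions allowed, such that
$(u,v),(v,w),(w,u)\in\Gamma$. Let $\mathcal N$ be the number of triangles. We
bound $E$ by comparing upper and lower bounds for $\mathcal N$.

\medskip
\emph{Step 1: $\Gamma$ carries most of the energy.} We claim that
\begin{equation}\label{eq:light}
\sum_{(u,v)\in U^2\setminus\Gamma}\delta(v-u)\le E/16 .
\end{equation}
Fix $y$ and let $V_y=\{u\in U_y:W(u,u+y)\le\theta\}$. The number of solutions
of $u+b=u'+b'$ with $u,u'\in V_y$ and $b,b'\in B$ is
\[
\sum_{u,u'\in V_y}r_{B-B}(u'-u)\le\sum_{u\in V_y}W(u,u+y)\le\theta|V_y| .
\]
The first inequality holds because $x=u'-u$ satisfies $u+x\in U$ and
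$u+y+x\in U$.

By the definition of $U$, at least $|V_y||B|/2$ pairs $(u,b)\in V_y\times B$
have both $u+b$ and $u+y+b$ popular. By Cauchy--Schwarz, these pairs give at
least $|V_y||B|^2/(4\theta)$ distinct sums $s=u+b$. Hence
\[
\sum_sr_{A+B}(s)r_{A+B}(s+y)\ge\frac{r_0^2|B|^2}{4\theta}|V_y| .
\]
Multiply by $\delta(y)$, sum over $y$, and use $\delta\le r_{A-A}$. This gives
\[
\frac{r_0^2|B|^2}{4\theta}\sum_y\delta(y)|V_y|
\le\int|\widehat{1_A}|^4|\widehat{1_B}|^2\le\te_A^4\te_B^2 ,
\]
which is \eqref{eq:light}. In particular, $\Gamma$ is nonempty.

\medskip
\emph{Step 2: $\Gamma$ has few edges and few triangles.} By H\"older's
inequality and \eqref{eq:control},
\begin{equation}\label{eq:edges}
\theta|\Gamma|\le\sum_{u,v}W(u,v)=\sum_xr_{B-B}(x)\delta(x)^2
\lesssim\cc_A^2\cc_Bn^2 .
\end{equation}
Next, $W=HH^T$, where $H(u,x)=r_{B-B}(x)^{1/2}1_U(u+x)$. Let $H_j$ be the part
of $H$ in the columns $Z_j=\{x:2^j\le r_{B-B}(x)<2^{j+1}\}$. Entrywise,
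$H_j\le2^{(j+1)/2}M_A[U,Z_j]$. Also $|Z_j|\le8^{-j}\cc_B^3n^2$ by
\eqref{eq:control}. So $\|H_j\|_6^6\le8\hh_A^6\cc_B^3n^3$. There are
$O(\log 2n)$ values of $j$, and therefore
\begin{equation}\label{eq:upper}
\theta^3\mathcal N\le\tr(W^3)=\|H\|_6^6\lesssim\hh_A^6\cc_B^3n^3 .
\end{equation}

\medskip
\emph{Step 3: $\Gamma$ has many triangles.} A pair $(u,v)\in U^2$ lies in
$U_x^2$ for exactly $\delta(v-u)$ values of $x$. So \eqref{eq:light} says that
$\sum_x|U_x^2\setminus\Gamma|\le E/16$. It follows that those $x$ with
$|U_x^2\setminus\Gamma|>\delta(x)^2/6$ contribute at most $3E/8$ to
$\sum_x\delta(x)^2$.

Put $\lambda=E/(16|\Gamma|)$. By \eqref{eq:light} again,
\[
\sum_{x:\,\delta(x)\le\lambda}\delta(x)^2
=\sum_{\substack{u,v\in U\\ \delta(v-u)\le\lambda}}\delta(v-u)
\le\frac E{16}+\lambda|\Gamma|=\frac E8 .
\]
Call $x$ \emph{good} if $\delta(x)>\lambda$ and
$|U_x^2\setminus\Gamma|\le\delta(x)^2/6$. We have shown that
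$\sum_{x\text{ good}}\delta(x)^2\ge E/2$. If $x$ is good, then at least half
of the triples in $U_x^3$ are triangles.

For $\mathbf u\in U^3$, let $m(\mathbf u)$ be the number of $z$ with
$\mathbf u\in U_z^3$. By \eqref{eq:control},
\[
\sum_{\mathbf u\in U_x^3}m(\mathbf u)=\sum_z|U_x\cap U_z|^3
\le\sum_zr_{A-U_x}(z)^3\lesssim\cc_A^3\delta(x)^2 .
\]
For good $x$, Cauchy--Schwarz now gives
\[
\sum_{\text{triangles }\mathbf u\in U_x^3}\frac1{m(\mathbf u)}
\gtrsim\frac{\delta(x)^6}{\cc_A^3\delta(x)^2}
\ge\frac{\lambda^2\delta(x)^2}{\cc_A^3}.
\]
When we sum over good $x$, each triangle receives total weight at most one.
Hence
\begin{equation}\label{eq:lower}
\mathcal N\gtrsim\frac{\lambda^2E}{\cc_A^3}\gg\frac{E^3}{\cc_A^3|\Gamma|^2}.
\end{equation}

\medskip
\emph{Step 4: conclusion.} Combining \eqref{eq:edges}, \eqref{eq:upper} and
\eqref{eq:lower} gives $\theta^5E^3\lesssim\cc_A^7\cc_B^5\hh_A^6n^7$. Since
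$\theta\gtrsim En^4/(K^2\te_A^4\te_B^2)$, we obtain
\[
E^8\lesssim K^{10}n^{-13}\,\te_A^{20}\te_B^{10}\,\cc_A^7\cc_B^5\,\hh_A^6 .
\]
Exchanging $A$ and $B$ gives a set $U'\subset B$ with $|U'|\ge|B|/2$ whose
energy $E'$ satisfies the corresponding bound. Two applications of
Cauchy--Schwarz give
\[
(EE')^{1/2}\ge\sum_sr_{U+U'}(s)^2\ge\frac{|U|^2|U'|^2}{Kn}\gtrsim\frac{n^3}K .
\]
Multiplying the two energy bounds, we find that
\[
n^{74}\lesssim K^{36}(\cc_A\cc_B)^{12}(\hh_A\hh_B)^6(\te_A\te_B)^{30}
=K^{36}n^{74}\omega(A)\omega(B).\qedhere
\]
\end{proof}

\section{Proofs of the main results}

Let $A_0\subset A$ and $A_1=f(A_0)$ be given by Proposition~\ref{prop:dual}.
Write $\kappa_i,\rho_i,\tau_i,\omega_i$ for the parameters of $A_i$. Since
$\kappa_0\le\rho_0$, each of $\kappa_0,\rho_0,\tau_0$ is
$\lesssim1/(n\kappa_1)$. Apply Lemma~\ref{lem:diff} to $A_0$, and
Proposition~\ref{prop:sum} to the pair $(A_0,A_0)$. We get
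\begin{equation}\label{eq:master}
|A-A|^3\gtrsim n^3(n\kappa_1)^2,\qquad
|A+A|^{18}\gtrsim n^{18}(n\kappa_1)^{11}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The matrix $M_{A_1}[f(A)+C,-C]$ has $|A_1||C|$ ones. Hence
$\cc(A_1)^3\ge|A_1|^3|C|/|f(A)+C|^2$, and so
$n\kappa_1\gtrsim n^2|C|/|f(A)+C|^2$. Substitute this into \eqref{eq:master}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Proposition~\ref{prop:dual} and the inequality $\kappa_1\le\rho_1$ give
\begin{align*}
(\kappa_0\tau_0)(\kappa_1\tau_1)
&\le(\kappa_0\rho_1)(\tau_0\tau_1)\lesssim n^{-2},\\
(\kappa_0\tau_0)^{11}\omega_1^2
&\le(\kappa_0\rho_1)^{11}(\tau_0\kappa_1)(\tau_0\tau_1)^{10}\lesssim n^{-22},\\
\omega_0\omega_1
&\le(\kappa_0\rho_1)^4(\rho_0\kappa_1)^2(\tau_0\tau_1)^5\lesssim n^{-11}.
\end{align*}
The first line and Lemma~\ref{lem:diff}, applied to $A_0$ and to $A_1$, give
\eqref{eq:dd}.

For \eqref{eq:ds}, apply Lemma~\ref{lem:diff} to $A_0$ and
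Proposition~\ref{prop:sum} to $(A_1,A_1)$. By the second line,
\[
\Big(\frac{|A-A|}n\Big)^{33}\Big(\frac{|f(A)+f(A)|}n\Big)^{36}\gtrsim n^{22}.
\]

The third line and Proposition~\ref{prop:sum}, applied to $(A_0,A_1)$, give
$(|A+f(A)|/n)^{36}\gtrsim n^{11}$. This is \eqref{eq:af}.

Finally, choose $B_0\subset B$ and $B_1=g(B_0)$ by
Proposition~\ref{prop:dual}, so that $\omega(B_0)\omega(B_1)\lesssim n^{-11}$
as well. Apply Proposition~\ref{prop:sum} to $(A_0,B_0)$ and to $(A_1,B_1)$,
and multiply. This gives $(|A+B||f(A)+g(B)|/n^2)^{36}\gtrsim n^{22}$, which is
\eqref{eq:ss}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) If $A=\{a_1<\dots<a_n\}$ is convex, there is a strictly concave $f$ with
$f(a_i)=i$. Apply Theorem~\ref{thm:C} with $C=\{1,\dots,n\}$, for which
$|f(A)+C|<2n$.

(b) We may assume $A\subset(0,\infty)$, by passing to the larger of the
positive and negative parts and changing sign if necessary. Let $f$ be an
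admissible function that agrees with $\log$ on $A$. In the definition of
$d^\times(A_0)$, split $Y$ by sign and take logarithms. Then
\eqref{eq:control} gives
$d^\times(A_0)\lesssim\cc(A_1)^3/|A_0|\lesssim n\kappa_1$. Applying (E3) to
$A_0$, we get
\[
n\kappa_1\gtrsim\frac{n^{38}}{|AA|^{12}|A+A|^{16}} .
\]
The second bound in \eqref{eq:master} now yields
$|A+A|^{194}|AA|^{132}\gtrsim n^{436}$. Take square roots.
\end{proof}

\end{document}
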